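\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,times,amsmath,amsthm,amssymb,enumerate,url}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\fram}{\mathfrak{m}}
\newcommand{\fran}{\mathfrak{n}}
\newcommand{\frap}{\mathfrak{p}}
\newcommand{\fraq}{\mathfrak{q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title{A note on the existence of lim Cohen-Macaulay algebras in mixed characteristic}
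\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a complete noetherian local domain of mixed characteristic $(0,p)$ with perfect residue field. If $R[1/p]$ is regular, we construct module-finite extensions of $R$ that form a lim Cohen-Macaulay sequence. This proves a conjecture of Bhatt-Hochster-Ma for such rings, in particular for all isolated singularities, even though $R$ need not have any Cohen-Macaulay module-finite extension. If $R[1/p]$ is only locally a complete intersection, we obtain a weakly lim Cohen-Macaulay sequence. The main step is to find a finite extension of $R$ that is \'etale over a power series ring away from $p$.
\end{abstract}

\maketitle

\section{Introduction}

The higher Koszul homology of a system of parameters measures how far a module is from being Cohen-Macaulay (CM). In many arguments this homology does not have to vanish: it only has to be small compared with the module. This note concerns rings whose finite extensions achieve this, in the following sense.

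\begin{definition}
\label{def:lim}
Let $R$ be a noetherian local domain, and let $M_1,M_2,\dots$ be finitely generated $R$-modules of positive rank. The sequence $\{M_j\}$ is {\em lim CM} if for every system of parameters $x$ and every $i>0$ we have
\[ \ell\big(H_i(x;M_j)\big)/\rk(M_j) \to 0. \]
It is {\em weakly lim CM} if $\chi_1(x;M_j)/\rk(M_j) \to 0$ for every $x$, where $\chi_1(x;M) = \sum_{i>0} (-1)^{i-1}\ell(H_i(x;M))$.
\end{definition}

These notions come from \cite{BHM} and \cite{Ma}.\footnote{One may also divide by the minimal number of generators, as in \cite{BHM}. That number is at least the rank, so the conditions above imply the resulting ones.} They are substitutes for objects that often do not exist. The union of all finite extensions of an excellent local domain is CM in characteristic $p$ \cite{HH}, and it is CM modulo $p$ in mixed characteristic \cite{BhattCM}. However, Bhatt found a $p$-adic obstruction which can prevent any single finite extension from being CM \cite{BhattSmall}; see \cite{ST} for mixed characteristic. Over $\mathbf{C}$, counterexamples to the existence of finitely generated maximal CM modules have now been announced as well \cite{Anghel,Chen,OpenAI}.

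Bhatt, Hochster and Ma conjectured that complete local domains with algebraically closed residue field carry lim CM sequences. In characteristic $p$ the rings $R^{1/p^j}$ form one. Mixed characteristic has no such canonical supply, and this is the case that matters for Serre's intersection multiplicities. There, sequences have been constructed for special families \cite{BHM}, and for rings that come with a Frobenius lift or a perfectoid tower \cite{IS}. In the other direction, Anghel and Chindea have found complete normal local domains with no lim CM sequence \cite{AC}. We prove an existence theorem whose only geometric hypothesis concerns the generic fibre.

\begin{theorem}
\label{thm:main}
Let $R$ be a complete noetherian local domain of characteristic $0$ whose residue field is perfect of characteristic $p$.
\begin{enumerate}[(1)]
\item If $R[1/p]$ is regular, then there are module-finite extensions of domains $R \subset S_j$, with $S_j[1/p]$ regular, that form a lim CM sequence.
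\item If $R[1/p]$ is locally a complete intersection, then there are module-finite extensions $R \subset S_j$ that form a weakly lim CM sequence.
\end{enumerate}
\end{theorem}

Nothing is assumed about $R/pR$, about the depth of $R$, or about gradings. For instance, (1) covers every isolated singularity of mixed characteristic with perfect residue field. Some of these have no CM finite extension (Example \ref{ex:nosmall}), so for them the obstruction of \cite{BhattSmall} is present in every finite extension and yet disappears asymptotically. We do not treat arbitrary generic fibres; see Remark \ref{rmk:limits}. Part (1) rests on the following strengthening of the Cohen structure theorem.

\begin{theorem}
\label{thm:belyi}
Let $R$ be as in Theorem \ref{thm:main} (1), of dimension $d$ and with residue field $k$. Then there is a module-finite extension of domains $R \subset S$ and a finite map $W(k)[[z_1,\dots,z_{d-1}]] \to S$ that becomes \'etale after inverting $p$.
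\end{theorem}

This is a relative of theorems of Kedlaya \cite{Kedlaya} and Achinger \cite{Achinger}, which produce finite \'etale maps to affine space (or to a polydisc) after shrinking, or once \'etale coordinates are given. In our situation shrinking is not allowed, and the cotangent bundle of $R[1/p]$ obstructs the existence of coordinates. We remove that obstruction by a ramified cover.

\subsection*{A summary of the proof}
Suppose first that $R$ is finite over $A = W(k)[[z]]$ and \'etale away from $p$. After adjoining all $p$-power roots of $p$ and $z$, the cover $A \to R$ tilts to a finite cover $k[[t,z]] \to T$. The rings $T^{1/q}$ are lim CM. We lift them, modulo $p^{1/p}$ and after a flat base change, to finite $R$-algebras. This is where almost purity is used.

In general, embed $\Spec(R[1/p])$ in a polydisc. A thin tube around it is open in the polydisc, so it has \'etale coordinates, and adding high $p$-th powers to these makes the resulting map finite. The first case therefore applies to the tube. If the normal bundle is trivial, then $R$ is cut out of the tube by part of a system of parameters, and we can return to $R$. The remaining task is to trivialise the normal bundle. For this we show that the class of any vector bundle, minus its rank, is the class of the cotangent complex of a finite flat cover. The covers are pulled back from multisections of flag bundles and from maps of abelian varieties onto projective spaces.

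\subsection*{Notation}
We fix a perfect field $k$ of characteristic $p$ and set $W = W(k)$. All complete local rings below have residue field finite over $k$, and $\ell$ denotes length over $W$. This differs from the usual length by the degree of the residue field. We write $\chi(x;M) = \ell(M/xM) - \chi_1(x;M)$ for the Euler characteristic of the Koszul complex. Over a local domain $R$ one has $\chi(x;M) = \chi(x;R)\,\rk(M)$ and $\chi(x;R)>0$. For a complete local $W$-algebra $Q$, the finite $Q$-module of continuous differentials over $W$ is denoted $\Omega_Q$. A finite algebra $Q$ over $A = W[[z_1,\dots,z_n]]$ is {\em \'etale away from $p$} if $Q$ is nonzero and $p$-torsion-free, and $Q[1/p]$ is \'etale over $A[1/p]$. We abbreviate ``local complete intersection'' to lci.

\section{Proof}

\subsection{Remarks on Koszul homology}

The exact triangle relating the Koszul complexes on $a$, $ab$ and $b$ gives
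\begin{equation}
\label{eq:powers}
\ell\big(H_i(x_1^{a_1},\dots,x_d^{a_d};M)\big) \leq a_1 \cdots a_d \cdot \ell\big(H_i(x_1,\dots,x_d;M)\big)
\end{equation}
for any system of parameters $x$. This lets us test the lim CM property on one system of parameters, as in \cite{BHM}.

\begin{lemma}
\label{lem:sop}
Let $x$ and $y$ be systems of parameters of a $d$-dimensional complete local ring. There is a constant $C$ such that $\ell(H_i(y;M)) \leq C \sum_{j \geq i} \ell(H_j(x;M))$ for all $i$ and all finitely generated modules $M$.
\end{lemma}
\begin{proof}
Choose $N$ such that $x^N = (x_1^N,\dots,x_d^N)$ lies in the ideal $(y)$. The Koszul complex on $(y,x^N)$ is then isomorphic to the one on $(y,0,\dots,0)$, so $H_i(y;M)$ is a summand of $H_{i+d}(y,x^N;M)$. The latter is filtered by subquotients of the modules $H_a(y;H_j(x^N;M))$ with $a+j = i+d$. These vanish unless $j \geq i$, and have length at most $2^d\, \ell(H_j(x^N;M))$. Now apply \eqref{eq:powers}.
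\end{proof}

\subsection{Covers that are \'etale away from $p$}

The use of almost purity to control local cohomology along a tower goes back to Faltings \cite{Faltings}, and tilting is used to produce lim CM sequences in \cite{IS}. We give a direct construction suited to our purpose.

\begin{notation}
Set $A = W[[z_1,\dots,z_n]]$ and $B = k[[t,z_1,\dots,z_n]]$. For $m \geq 0$, put
\[ A_m = W[p^{1/p^m}][[z_1^{1/p^m},\dots,z_n^{1/p^m}]] \quad \text{and} \quad B_m = B^{1/p^m}, \]
with unions $A_\infty$ and $B_\infty$. For $m<\infty$ these are regular local rings with residue field $k$, and the transition maps are free of rank $p^{n+1}$. We identify $A_m/p = B_m/t$ by sending $p^{1/p^m}$ to $t^{1/p^m}$. Hats denote $p$-adic or $t$-adic completions.
\end{notation}

\begin{lemma}
\label{lem:closure}
Let $(C_m,\varpi)$ be either $(A_m,p)$ or $(B_m,t)$. Let $E$ be a finite \'etale $C_0[1/\varpi]$-algebra. For $0 \leq m \leq \infty$, let $E_m$ be the integral closure of $C_m$ in $E \otimes_{C_0} C_m$.
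\begin{enumerate}[(1)]
\item There is an integer $c \geq 1$ such that, for every $m$, multiplication by $\varpi^c$ on $E_m$ factors through a finite free $C_m$-module and has image in $E_0 \otimes_{C_0} C_m$.
\item We have $\widehat{E}_\infty[1/\varpi] = E \otimes_{C_0} \widehat{C}_\infty$, and the power-bounded elements of this ring are the elements of $\widehat{E}_\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
For suitable $c$, the product of $\varpi^c$ with the diagonal idempotent of $E \otimes E$ can be written as $\sum_{j=1}^s a_j \otimes b_j$ with $a_j,b_j \in E_0$. Then $\varpi^c y = \sum_j \Tr(a_j y) b_j$ for all $y \in E \otimes_{C_0} C_m$. If $y \in E_m$, the traces lie in $C_m$ by normality. This proves (1), and shows that $E_m$ is finite over $C_m$ for $m < \infty$.

Let $\alpha:E_\infty \to C_\infty^s$ and $\beta:C_\infty^s \to E_\infty$ be the maps just constructed. Both rings in (2) are identified, as topological modules, with the image of the idempotent $\varpi^{-c}\alpha\beta$ on $\widehat{C}_\infty[1/\varpi]^s$. Hence they agree. For $y \in E_m[1/\varpi]$ with $m<\infty$, let $\nu(y)$ be the minimum of $v(y)$ over the valuations $v$ attached to height one primes of $E_m$ containing $\varpi$, normalised by $v(\varpi)=1$. This does not depend on $m$. By normality, for $r \in \Z[1/p]$ we have $\nu(y) \geq r$ exactly when $y \in \varpi^r E_\infty$. So $e^{-\nu}$ is a power-multiplicative norm on $E_\infty[1/\varpi]$ which defines the $\varpi$-adic topology and has unit ball $E_\infty$. On the completion it is still power-multiplicative, with unit ball $\widehat{E}_\infty$. The second assertion of (2) follows.
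\end{proof}

We use the following form of almost purity \cite[Proposition 5.17, Theorem 7.9]{Scholze}; see also \cite{KL}. Let $C$ be a perfectoid algebra over the completion of $W[p^{1/p^\infty}][1/p]$, and let $C'$ be finite \'etale over $C$. Then $C'$ is perfectoid, its tilt $C'^{\flat}$ is finite \'etale over $C^\flat$, and $C'^{\circ}/p \simeq C'^{\flat\circ}/t$ as algebras over $C^\circ/p \simeq C^{\flat\circ}/t$.

\begin{lemma}
\label{lem:tilt}
Let $Q$ be \'etale away from $p$ over $A$, and let $Q_\infty$ be the integral closure of $A_\infty$ in $Q \otimes_A A_\infty[1/p]$. There is a finite \'etale $B[1/t]$-algebra with the following property. If $T$ is the integral closure of $B$ in it, and $T_\infty = \bigcup_q T^{1/q}$ is the perfection of $T$, then $Q_\infty/p \simeq T_\infty/t$ as algebras over $A_\infty/p = B_\infty/t$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:closure} (2) and the equality $A_\infty/p = B_\infty/t$, the ring $\widehat{A}_\infty[1/p]$ is perfectoid with tilt $\widehat{B}_\infty[1/t]$. The tilt of $Q \otimes_A \widehat{A}_\infty[1/p]$ is therefore finite \'etale over $\widehat{B}_\infty[1/t]$. Since $B_\infty$ is henselian along $t$, base change from $B_\infty[1/t]$ to $\widehat{B}_\infty[1/t]$ is an equivalence on finite \'etale algebras \cite[Proposition 5.4.53]{GR}. So is base change along the purely inseparable extension $B[1/t] \to B_\infty[1/t]$. Thus the tilt has the form $E \otimes_B \widehat{B}_\infty$ with $E$ finite \'etale over $B[1/t]$.

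\'Etaleness gives $E \otimes_B B_m = E^{1/p^m}$, so $E_\infty$ is the perfection of $T = E_0$. By Lemma \ref{lem:closure} (2), the power-bounded subrings on the two sides are $\widehat{Q}_\infty$ and $\widehat{T}_\infty$. Reducing them modulo $p$ and $t$ gives the claim.
\end{proof}

\begin{proposition}
\label{prop:etale}
Let $Q$ be a domain that is \'etale away from $p$ over $A$. Then there are module-finite extensions of domains $Q \subset S_j$, with $S_j[1/p]$ regular, that form a lim CM sequence of $Q$-modules.
\end{proposition}
\begin{proof}
Take $Q_\infty$ and $T$ as in Lemma \ref{lem:tilt}, and let $c$ be the constant of Lemma \ref{lem:closure} (1) for $T$. Write $\pi = p^{1/p}$, and let $q \geq pc$ be a power of $p$.

{\em Step 1: an estimate in characteristic $p$.} Multiplication by $t^c$ on $T$ factors through a free $B$-module. Hence $t^c$ kills $H_i(z^q;T)$ for $i > 0$, and it kills the $t$-power torsion of $H_0(z^q;T)$. Consider the exact sequence
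\[ 0 \to H_i(z^q;T)/t^a \to H_i(t^a,z^q;T) \to H_{i-1}(z^q;T)[t^a] \to 0. \]
For $i>0$, its outer terms do not depend on $a \geq c$. Using \eqref{eq:powers}, we get
\begin{equation}
\label{eq:charp}
\ell\big(H_i(t^{q/p},z^q;T)\big) = \ell\big(H_i(t^{c},z^q;T)\big) \leq q^n\, \ell\big(H_i(t^c,z;T)\big) \qquad (i>0).
\end{equation}

{\em Step 2: lifting $T^{1/q}$.} The ring $Q_\infty$ is a finite product of domains; let $\epsilon$ be a primitive idempotent. As $Q$ is finite over $A$, we may take $q$ so large that the image of $T^{1/q}$ in $T_\infty/t = Q_\infty/p$ contains the images of $Q$ and $\epsilon$. Put
\[ T_q = T^{1/q} \otimes_{B^{1/q}} B_\infty, \]
which is a subring of $T_\infty$ by flatness. Taking $q$-th roots in the inclusion $t^c T_\infty \subset T \otimes_B B_\infty$ shows that $t^{1/p} T_\infty \subset T_q$. Let $\Sigma \subset Q_\infty$ be the preimage of the subring $T_q/tT_\infty$ of $T_\infty/t = Q_\infty/p$. It is an $A_\infty$-algebra that contains $Q$, $\epsilon$ and $\pi Q_\infty$. Since $p \geq 2$, we have $pQ_\infty \subset \pi\Sigma$ and $tT_\infty \subset t^{1/p}T_q$. The equality $\Sigma/pQ_\infty = T_q/tT_\infty$ therefore induces an isomorphism
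\begin{equation}
\label{eq:compare}
\Sigma/\pi\Sigma \simeq T_q/t^{1/p}T_q.
\end{equation}

{\em Step 3: descent to a finite level.} Choose a finite set $\Gamma \subset \Sigma$ that contains $\epsilon$, generators of the $A$-module $Q$, and lifts of generators of the right hand side of \eqref{eq:compare}. Let $N$ be its $A_\infty$-span. Then $\Sigma = N + \pi\Sigma$, and so $\Sigma = N + p^a \Sigma$ for all $a$. By Lemma \ref{lem:closure} (1), some power of $p$ carries $Q_\infty$ into $Q \otimes_A A_\infty \subset N$. Hence $\Sigma = N$.

Choose $m$ with $p^m \geq q$ and $\Gamma \subset Q \otimes_A A_m[1/p]$, and put $S = A_m[\Gamma]$. This is a finite $A_m$-algebra containing $Q$, with $S[1/p] = Q \otimes_A A_m[1/p]$. Flatness gives $S \otimes_{A_m} A_\infty = \Sigma$. Both sides of \eqref{eq:compare} are thus base changes of finitely presented $A_m/\pi$-modules. After increasing $m$, we obtain an isomorphism of $A_m/\pi$-modules
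\[ S/\pi S \simeq (T^{1/q}/t^{1/p}) \otimes_{B^{1/q}} B_m. \]

{\em Step 4: conclusion.} The elements $\pi$ and $t$ are nonzerodivisors on $S$ and $T$ respectively, and $B_m$ is free of rank $(p^m/q)^{n+1}$ over $B^{1/q}$. So for $i>0$, \eqref{eq:powers} and \eqref{eq:charp} give
\[ \ell\big(H_i(p,z;S)\big) \leq p\cdot \ell\big(H_i(\pi,z;S)\big) = p\,(p^m/q)^{n+1}\, \ell\big(H_i(t^{q/p},z^q;T)\big) \leq \frac{C}{q}\, p^{m(n+1)}, \]
where $C$ is independent of $q$ and $m$. The factor $\epsilon S$ of $S$ satisfies the same bound. It is a domain, finite and torsion-free over $A_m$, so its rank over $A$ is at least $p^{m(n+1)}$. The finite map $Q \to \epsilon S$ is injective for dimension reasons, and $\epsilon S[1/p]$ is \'etale over $A_m[1/p]$, hence regular. Now let $q \to \infty$ and apply Lemma \ref{lem:sop}.
\end{proof}

\subsection{Covers with prescribed cotangent class}

For a finite flat lci morphism $Y \to X$, let $\delta(Y/X) \in K_0(Y)$ be the class of the cotangent complex. If $Y$ is embedded in a smooth $X$-scheme $P$ with conormal bundle $\calN$, then $\delta(Y/X) = [\Omega_{P/X}|_Y] - [\calN]$. This class commutes with base change and is additive in towers. We suppress pullbacks from the notation.

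\begin{lemma}
\label{lem:line}
Let $X$ be a noetherian affine $\Q$-scheme and $L$ a line bundle on $X$. For all large integers $a$, there is a finite flat surjective lci map $Y \to X$ with $\delta(Y/X) = a(1-[L])$.
\end{lemma}
\begin{proof}
For large $a$, the bundle $L^{-1}$ is generated by $a$ sections. These define a map $X \to \P^{a-1}$ under which $\calO(-1)$ pulls back to $L$. Let $C \to \P^1$ be a double cover by an elliptic curve over $\Q$. The composite
\[ C^{a-1} \to (\P^1)^{a-1} \to \mathrm{Sym}^{a-1}(\P^1) = \P^{a-1} \]
is a finite surjection of smooth varieties, so it is flat and lci. The cotangent bundle of the source is trivial. By the Euler sequence, the class $\delta$ of this map is $(a-1) - (a[\calO(-1)] - 1) = a(1-[\calO(-1)])$. Take $Y = X \times_{\P^{a-1}} C^{a-1}$.
\end{proof}

Only positive coefficients occur in this lemma. On a flag variety that is no restriction, because of the relations supplied by the Weyl group.

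\begin{proposition}
\label{prop:class}
Let $X$ be a noetherian affine $\Q$-scheme and $\calE$ a vector bundle of rank $r$ on $X$. There is a finite flat surjective lci map $Y \to X$ with $\delta(Y/X) = [\calE] - r$.
\end{proposition}
\begin{proof}
Choose a surjection $\calO_X^N \to \calE$. It gives a map from $X$ to the Grassmannian $G$ of rank $r$ quotients of $\Q^N$; we write $\calE$ also for the universal quotient. Let $F \to G$ be the projection from the variety of full flags, and let $L_1,\dots,L_N$ be the tautological line bundles on $F$. For $\lambda \in \Z^N$, set $L^\lambda = \bigotimes_i L_i^{\lambda_i}$. Fix a very ample bundle $\calO(1)$ of this form and an integer $e > \dim(G)$.

We first choose a multisection, following \cite{KV}. Suppose $Z' \subset F$ is closed and its fibres over $G$ have the same pure dimension, which is positive. A projective variety of positive dimension imposes more than $e$ conditions on forms of degree $e$. By a dimension count, a general form of degree $e$ therefore contains no component of any geometric fibre of $Z' \to G$. Start from $F$ and cut by $h = \dim(F) - \dim(G)$ such forms in turn. The resulting subscheme $Z$ is cut out in each fibre by a regular sequence. So $Z \to G$ is finite, flat, surjective and lci, with $\delta(Z/G) = [\Omega_{F/G}] - h[\calO(-e)]$.

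On $F$, both $\calE$ and $\Omega_{F/G}$ are filtered by line bundles $L^\lambda$. Hence the rank zero class
\[ \eta = [\calE] - r - [\Omega_{F/G}] + h[\calO(-e)] \in K_0(F) \]
can be written as $\sum_{\lambda \in \Lambda} n_\lambda (1-[L^\lambda])$, with $n_\lambda \in \Z$ and with $\Lambda \subset \Z^N$ a finite set stable under permutations. The sum $\sum_{\lambda \in \Lambda} [L^\lambda]$ is a symmetric Laurent polynomial in the $[L_i]$. The $j$-th elementary symmetric function of the $[L_i]$ is $[\wedge^j \calO_F^N] = \binom{N}{j}$, so this polynomial has the same value as when every $[L_i]$ is replaced by $1$. In other words, $\sum_{\lambda \in \Lambda}(1-[L^\lambda]) = 0$. Consequently
\[ \eta = \sum_{\lambda \in \Lambda} (n_\lambda + a)(1-[L^\lambda]) \qquad \text{for every } a \in \Z. \]

The scheme $Y_1 = X \times_G Z$ is affine and maps to $F$. Take $a$ large, apply Lemma \ref{lem:line} on $Y_1$ to each $L^\lambda$ with the integer $n_\lambda + a$, and let $Y$ be the fibre product over $Y_1$ of the resulting covers. Then $\delta(Y/Y_1) = \eta$, and so $\delta(Y/X) = \eta + \delta(Z/G) = [\calE] - r$.
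\end{proof}

\subsection{The main theorem}

We first fix a presentation of $R$.

\begin{notation}
Let $R$ be a complete local domain of characteristic $0$ and dimension $d$, with residue field $k$. Assume that $X = \Spec(R[1/p])$ is lci. Write $R = P_0/I_0$ with $P_0 = W[[\xi_1,\dots,\xi_e]]$.
\end{notation}

The ring $Q$ in the next statement is the tube mentioned in the introduction.

\begin{proposition}
\label{prop:tube}
For every integer $N$, there are a $p$-torsion-free complete local $W$-algebra $Q$, a local $W$-algebra map $\phi:P_0 \to Q$, and elements $u_1,\dots,u_c \in \fram_Q$ with the following properties.
\begin{enumerate}[(a)]
\item $\phi(I_0) \subset p^N Q \cap (u)$, and the induced map $R \to Q/(u)$ is finite.
\item $Q$ is equidimensional of dimension $d+c$.
\item There are $x_1,\dots,x_n \in \fram_Q$, with $n = d+c-1$, whose differentials generate $\Omega_Q[1/p]$.
\end{enumerate}
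\end{proposition}
\begin{proof}
The module $\calE = (I_0/I_0^2)[1/p]$ is a vector bundle on $X$, say of rank $r$. Let $Y \to X$ be the cover given by Proposition \ref{prop:class}. Multiplying generators of $\calO(Y)$ by powers of $p$, we find a finite $p$-torsion-free $R$-algebra with generic fibre $Y$. Let $R'$ be one of its local factors, and replace $Y$ by the open and closed subscheme $\Spec(R'[1/p])$. By flatness every minimal prime of $R'$ contracts to zero in $R$, so $R'$ is equidimensional of dimension $d$.

Choose a surjection $P_0[w_1,\dots,w_M] \to R'$ of $P_0$-algebras, and let $P$ be the completion of the source at the preimage of $\fram_{R'}$. Then $P \simeq W(k')[[x_1,\dots,x_n]]$, where $k'$ is the residue field of $R'$, and $R' = P/I$. Completion does not change the conormal module. The regular immersions $Y \subset \A^M_X \subset \Spec(P_0[w][1/p])$ therefore show that $(I/I^2)[1/p]$ is projective, with class
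\[ [\calE] + \big(M - \delta(Y/X)\big) = r + M \in K_0(Y). \]
As $Y$ is affine, this module is stably free. Adjoining to $P$ further variables that map to zero in $R'$ adds free summands to $I/I^2$. We may thus assume that $(I/I^2)[1/p]$ is free, on the classes of $f_1,\dots,f_c \in I$. Here $c$ is the height of $I$, so $\dim(P) = n+1 = d+c$.

Let $g_1,\dots,g_s$ generate $I$. For some $a \geq 0$ there are relations
\begin{equation}
\label{eq:conormal}
p^a g_i = \sum_j \alpha_{ij} f_j + \sum_{j,l} \beta_{ijl}\, g_j g_l \qquad \text{with } \alpha_{ij},\beta_{ijl} \in P.
\end{equation}
We may increase $N$ so that $N \geq a$. Define $Q$ to be the quotient of
\[ P[[u_1,\dots,u_c,U_1,\dots,U_s]]\big/\big(f_j - p^{N+a}u_j,\ g_i - p^N U_i\big) \]
by its $p$-power torsion, and let $\phi$ be the composite $P_0 \to P \to Q$. Dividing \eqref{eq:conormal} by $p^{N+a}$ in $Q$ gives
\[ U_i = \sum_j \alpha_{ij}u_j + p^{N-a}\sum_{j,l} \beta_{ijl}\, U_jU_l. \]
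By Nakayama's lemma, $(U) \subset (u)$. So $Q/(u)$ is a quotient of $P/I = R'$. Conversely, $R'$ is $p$-torsion-free, so setting $u = U = 0$ defines a map $Q \to R'$. Hence $Q/(u) = R'$. Since $IQ = p^N (U)$, we get (a).

The equality $Q/(u) = R'$ also gives $\dim(Q) \leq d+c$. On the other hand, the minimal primes of $Q$ do not contain $p$. They are therefore minimal over $c+s$ equations in a regular local ring of dimension $\dim(P) + c+s$, and so have dimension at least $\dim(P) = d+c$. This proves (b). Finally, $\Omega_Q$ is generated by the $dx_i$, $du_j$ and $dU_i$. After inverting $p$, the defining equations express the $du_j$ and $dU_i$ in terms of the $dx_i$, which proves (c).
\end{proof}

Note that $Q/(p,u)$ is finite over $R/p$, so it has dimension at most $d-1$. By (b), the sequence $p,u_1,\dots,u_c$ is part of a system of parameters of $Q$. The next lemma is the perturbation trick of \cite{Kedlaya,Achinger}, in the setting of complete local rings.

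\begin{lemma}
\label{lem:perturb}
Let $Q$ be a $p$-torsion-free complete local $W$-algebra, equidimensional of dimension $n+1$. Suppose that $\Omega_Q[1/p]$ is generated by $dx_1,\dots,dx_n$, and let $p,y_1,\dots,y_n$ be a system of parameters. For large $M$, the elements
\[ z_i = y_i^{p^M} + p x_i \]
make $Q$ a finite algebra over $A = W[[z_1,\dots,z_n]]$ that is \'etale away from $p$.
\end{lemma}
\begin{proof}
The sequence $p,z$ is a system of parameters, so $Q$ is finite over $A$. By equidimensionality, each minimal prime of $Q$ contracts to zero. In $\Omega_Q[1/p]$, write $dy_i = p^{-b}\sum_j a_{ij}\,dx_j$ with $a_{ij} \in Q$. Then
\[ dz_i = p\Big(dx_i + p^{M-1-b}\, y_i^{p^M-1} \sum_j a_{ij}\,dx_j\Big). \]
For $M \geq b+2$, the matrix in parentheses is congruent to the identity modulo $p$, hence invertible over $Q$. So the $dz_i$ generate $\Omega_Q[1/p]$, and $Q[1/p]$ is unramified over $A[1/p]$.

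Let $A'$ be a strict henselisation of $A[1/p]$ at a prime; it is a normal domain. The finite unramified algebra $Q \otimes_A A'$ is a product of quotients of $A'$. Its minimal primes lie over the generic point of $A$, hence over that of $A'$. Each nonzero factor is therefore $A'$ itself, and $Q[1/p]$ is \'etale.
\end{proof}

When $X$ is regular, a thin enough tube retracts onto $X$. This is a case of Elkik's lifting lemma \cite{Elkik}, and we recall the argument.

\begin{lemma}
\label{lem:newton}
Suppose $X$ is regular. There is an integer $N$ with the following property. Let $Q$ be a $p$-torsion-free complete local $W$-algebra, and let $\phi:P_0 \to Q$ be a local $W$-algebra map with $\phi(I_0) \subset p^N Q$. Then there is a local $W$-algebra map $\psi:P_0 \to Q$ with $\psi(I_0) = 0$ and $\psi \equiv \phi \bmod p$.
\end{lemma}
\begin{proof}
Let $\fran$ be a maximal ideal of $P_0[1/p]$. Its residue field $\kappa$ is finite and separable over $W[1/p]$, so the differential $\fran/\fran^2 \to \bigoplus_i \kappa\, d\xi_i$ is surjective. It is then bijective, as both sides have dimension $e$. Regularity of $X$ now shows that the map $(I_0/I_0^2)[1/p] \to \bigoplus_i R[1/p]\,d\xi_i$ is injective on all closed fibres, and hence is split injective. Clearing denominators in a retraction, we find $a \geq 0$ and $\gamma_1,\dots,\gamma_e \in I_0$ such that
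\[ \sum_i \frac{\partial h}{\partial \xi_i}\, \gamma_i \equiv p^a h \pmod{I_0^2} \qquad \text{for all } h \in I_0. \]
Suppose $\phi(I_0) \subset p^N Q$ with $N > 2a$, and define $\phi'$ by $\phi'(\xi_i) = \phi(\xi_i) - p^{-a}\phi(\gamma_i)$. Then $\phi' \equiv \phi \bmod p^{N-a}$. Taylor expansion gives $\phi'(I_0) \subset p^{2N-2a}Q \subset p^{N+1}Q$. Iterating this construction and passing to the limit yields $\psi$.
\end{proof}

We can now prove both theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:belyi}]
Take $N$ from Lemma \ref{lem:newton}, and take $Q$, $\phi$ and $u$ from Proposition \ref{prop:tube}. The map $\psi$ of Lemma \ref{lem:newton} makes $Q$ an $R$-algebra. Choose a system of parameters $p,y_1,\dots,y_n$ of $Q$ with $y_i = u_i$ for $i \leq c$, and let $z_1,\dots,z_n$ be given by Lemma \ref{lem:perturb}. Put $Q' = Q/(z_1,\dots,z_c)$ and $A' = W[[z_{c+1},\dots,z_n]]$. By base change, $Q'$ is finite over $A'$, and $Q'[1/p]$ is nonzero and \'etale over $A'[1/p]$. Moreover,
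\[ Q'/pQ' = Q/(p,u_1^{p^M},\dots,u_c^{p^M}). \]
This ring is finite over $R$, by Proposition \ref{prop:tube} (a) and the congruence $\psi \equiv \phi \bmod p$. By completeness, $Q'$ is finite over $R$.

Let $S$ be the image of $Q'$ in a connected factor of $Q'[1/p]$. Then $S$ is a domain that is \'etale away from $p$ over $A'$. Its dimension is $n-c+1 = d$, so the finite map $R \to S$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (1), let $R \subset S$ be as in Theorem \ref{thm:belyi}, and apply Proposition \ref{prop:etale} to $S$. A system of parameters of $R$ is also one of $S$, and ranks over $R$ and $S$ differ by a constant factor. So the resulting sequence is lim CM over $R$.

For (2), take $Q$ and $u$ from Proposition \ref{prop:tube}, for any $N$. By Lemma \ref{lem:perturb}, $Q$ is \'etale away from $p$ over a power series ring. Replace $Q$ by its image in a connected factor of $Q[1/p]$. Now $Q$ is a domain of dimension $d+c$, still \'etale away from $p$, and $Q/(u)$ is still a finite $R$-algebra. Let $Q \subset Q_j$ be the extensions given by Proposition \ref{prop:etale}, and set $S_j = Q_j/uQ_j$.

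Let $x$ be a system of parameters of $R$, and let $\tilde{x}$ be a lift to $Q$ of its image in $Q/(u)$. Then $(u,\tilde{x})$ is a system of parameters of $Q$, and hence of the complete local domain $Q_j$. In particular $uQ_j$ has height $c$. As $Q_j[1/p]$ is regular, the modules $H_i(u;Q_j)$ with $i>0$ are killed by a power of $p$. They are thus finitely generated $R$-modules of rank zero, and $\chi(x;-)$ vanishes on them. The spectral sequence for Koszul homology then gives $\chi(x;S_j) = \chi(u,\tilde{x};Q_j)$. Since $S_j/xS_j = Q_j/(u,\tilde{x})Q_j$, we conclude that
\[ \chi(x;R)\,\rk_R(S_j) = \chi(u,\tilde{x};Q)\,\rk_Q(Q_j) \quad \text{and} \quad \chi_1(x;S_j) = \chi_1(u,\tilde{x};Q_j). \]
The first equality shows that $\rk_R(S_j)$ is a fixed positive multiple of $\rk_Q(Q_j)$; in particular, $R \to S_j$ is injective. The second then shows that $\chi_1(x;S_j)/\rk_R(S_j) \to 0$, because $\{Q_j\}$ is lim CM over $Q$.
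\end{proof}

The passage to a limit in Theorem \ref{thm:main} cannot be avoided, even for isolated singularities. The example below uses the main theorem of \cite{BhattSmall}: if $(D,L)$ is a polarised projective variety over $k$ with $H^i_{\mathrm{rig}}(D)_{<1} \neq 0$ for some $0 < i < \dim(D)$, then its completed section ring has no CM module-finite extension. Reduction modulo $p$ is used in the same way in \cite{ST}.

\begin{example}
\label{ex:nosmall}
Assume $k$ is algebraically closed. Let $E$ be an elliptic curve over $W$, and let $L$ be a very ample line bundle on $E^3$. Choose $g \in H^0(E^3,L)$ whose reduction cuts out a smooth surface $D \subset E_k^3$. Let $R_0$ be the completion of $\bigoplus_{i \geq 0} H^0(E^3,L^i)$ at its homogeneous maximal ideal, and put $R = R_0/(g-p)$.

The punctured spectrum of $R$ is regular. Along $p=0$ this follows from the smoothness of $D$. Where $p \neq 0$, it holds because $g$ has nonzero derivative along the rulings of the cone. The ring $R_0$ is a normal domain of dimension $5$, so $R$ has positive depth and connected punctured spectrum. Thus $R$ is a $4$-dimensional domain to which Theorem \ref{thm:main} (1) applies.

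Suppose $R$ had a CM module-finite extension $S$. We may take $S$ to be local of dimension $4$. Then $S/pS$ is CM of dimension $3$, so it equals the ring of functions on its own punctured spectrum. It is therefore a finite extension of the ring of functions on the punctured spectrum of $R/pR$, which is the completed section ring of $(D,L)$. But $D$ surjects onto $E_k$, so $H^1_{\mathrm{rig}}(D)_{<1} \neq 0$. This contradicts the theorem just quoted.
\end{example}

\begin{remark}
Let $V$ be a regular local ring. Let $\frap$ and $\fraq$ be primes of $V$ whose sum is primary to the maximal ideal, with $\dim(V/\frap) + \dim(V/\fraq) = \dim(V)$. It is shown in \cite{BHM} that Serre's multiplicity $\chi(V/\frap,V/\fraq)$ is positive as soon as both quotients carry lim CM sequences. Suppose $V$ is complete, possibly ramified, with perfect residue field of characteristic $p$. By Theorem \ref{thm:main}, this criterion applies whenever each of the two quotients either has characteristic $p$ or becomes regular after inverting $p$.
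\end{remark}

\begin{remark}
\label{rmk:limits}
The singularities of $R[1/p]$ cannot be ignored, because weakly lim CM sequences localise. Indeed, given a prime $\frap$ of $R$ and a system of parameters $x = (x',x'')$ with $x'$ a system of parameters of $R_\frap$, the associativity formula for multiplicities gives $\chi_1(x;M) \geq \chi_1(x';M_\frap)$, the right hand side being computed with lengths over $R_\frap$. So any obstruction at a prime of residue characteristic $0$ is an obstruction for $R$. Theorem \ref{thm:main} suggests that there are no others, but we have not proved this. In particular, we do not know whether a weakly lim CM sequence exists whenever $R[1/p]$ is CM; that would cover all normal $R$ of dimension $3$. Nor do we know whether the word ``weakly'' can be removed from Theorem \ref{thm:main} (2).
\end{remark}

\end{document}
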